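\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Exact Constant in Mott's Formula\\ for Free Fermions in Disordered Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the states at the Fermi energy are localized, classical conductivity theory fails at low frequency $\nu$. Mott predicted that it is replaced by the law $\sigma(\nu)\simeq\mathfrak m\,\nu^2(\ln\frac1\nu)^{d+1}$. We prove this law for the two-dimensional Anderson model, as an asymptotic equality with an explicit constant, at every energy in the region of complete localization. The constant $\mathfrak m$ is determined by the density of states and a direction-dependent localization length. In every dimension we obtain the same formula after averaging over an arbitrarily slowly growing number of frequency decades. At strong disorder the results hold at all temperatures. The proof reduces the Kubo formula to a renewal theorem for the logarithm of the Green function. This theorem is derived from Kneser's inequality for parallel sets and, in the plane, from a Mermin--Wagner argument applied to solutions of the Schr\"odinger equation.
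\end{abstract}

\tableofcontents

\section{Introduction}

The electric current carried by free fermions in a disordered crystal becomes deterministic on very small scales. Aza, Bru, de Siqueira Pedra and Ratsimanetrimanana \cite{ABPR} proved that the linear response current density concentrates around its macroscopic value exponentially fast in the volume; see also \cite{BPR}. The macroscopic value is governed by a conductivity measure \cite{KLM,KM,BPK}. These results do not say what the conductivity is, or whether it resembles the classical one.

Drude's theory gives a positive conductivity at zero frequency. For a Fermi energy $E$ among localized states, Mott \cite{Mott} argued that a field of low frequency $\nu$ is absorbed only by rare pairs of states whose tunnelling amplitude is of order $\nu$. If amplitudes decay like $\e^{-r/\ell}$, the two states are at distance $\ell\ln\frac1\nu$, up to an error of order $\ell$. Counting the pairs in such a thin shell gives
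\begin{equation}\label{mott}
\sigma(\nu)\simeq\frac{\pi|\mathbb S^{d-1}|}{4d}\,n(E)^2\,\ell^{d+2}\,\nu^2\Big(\ln\frac1\nu\Big)^{d+1},
\end{equation}
where $n$ is the density of states and $d$ the space dimension. Berezinskii \cite{Ber} obtained the one-dimensional law by summing diagrams, and Kirsch, Lenoble and Pastur \cite{KLP} gave a systematic heuristic derivation in any dimension.

The closest rigorous result in the literature is due to Klein, Lenoble and M\"uller \cite{KLM}. They constructed the conductivity measure and bounded its average over $[0,\nu]$ by $C\nu^2(\ln\frac1\nu)^{d+2}$. The additional logarithm comes from counting pairs in a ball instead of a shell. They pointed out that no convincing argument for the shell was known, and gave arguments in support of the exponent $d+2$. Related upper bounds are in \cite{CGH}. The difficulty is that the logarithm of a tunnelling amplitude is random, much like a passage time in first-passage percolation. For $d\geq2$ no transfer matrix is available, and the level sets could be rough. Even for first-passage balls, the bound of surface order in \cite{DHL} is obtained only for most radii.

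We prove that \eqref{mott} is exact in the plane, once $|\mathbb S^{d-1}|\ell^{d+2}$ is replaced by the integral over directions of the $(d+2)$-th power of the localization length. In dimension $d\geq3$ we prove the formula, with the same constant, for averages over many decades of frequency. There we fall short of the full statement: a bounded modulation with mean one in the variable $\ln\nu$ is not excluded. Our main results are Theorems \ref{thm:plane} and \ref{thm:all} and Corollary \ref{cor:beta}.

The proof has three parts. First, we show that $-\ln|G(x,y)|$, with $G$ the Green function, is close to a norm, although $G$ changes sign. Here we use Talagrand's inequality \cite{Tal} and a convexification in the spirit of Alexander \cite{Ale} and Tessera \cite{Tes}. Kneser's inequality \cite{Kne}, applied on all scales, then gives the volume of level shells of large but bounded thickness.

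The second part, which yields the exact limit, is specific to $d\leq2$. We take a solution $u$ of the Schr\"odinger equation as integration variable in place of the potential, as Kunz and Souillard \cite{KS} did on the line. The law of $u$ is then a Gibbs measure with the continuous symmetry $u\mapsto\e^tu$, and a modulation of Mott's law would break this symmetry. We exclude this by a Mermin--Wagner argument \cite{MW} in the second-order form of Pfister \cite{Pfi}. The interaction is singular, and we freeze the bad regions, following an idea of \cite{ISV,Ric}.

The third part justifies Mott's two-level picture. It starts from the finite-volume reduction of \cite{KLM} and uses Minami's lemma \cite{Min} together with interlacing, as in \cite{CGK}.

The material is arranged as follows:
\begin{itemize}
\item Section \ref{sec:setup} defines the model and its conductivity measure.
\item Section \ref{sec:main} states the results.
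\item Section \ref{sec:proofs} contains the proofs. The three parts just described are Sections \ref{sec:prelim}--\ref{sec:ampl}, Section \ref{sec:MW} and Section \ref{sec:two}. They are combined in Section \ref{sec:end}.
\item Appendix \ref{app} states the standard tools that we quote.
\end{itemize}

\begin{notation}
We write $|x|$ for the maximum norm, $|x|_2$ for the Euclidean norm, and $x\sim y$ for nearest neighbors in $\Z^d$. Cubes are $\Lambda_r(x)\doteq\{y\in\Z^d:|y-x|\leq r\}$ and $\Lambda_r\doteq\Lambda_r(0)$. Positive constants $C,c$ may change from line to line. They depend on the model and, locally uniformly, on the Fermi energy. The symbol $O(L^{-\infty})$ means $O(L^{-p})$ for every $p$.
\end{notation}

\section{Setup of the Problem}\label{sec:setup}

\subsection{Random Tight-Binding Model}

\noindent\underline{(i) Hamiltonian:} On $\ell^2(\Z^d)$, with canonical basis $\{\ee_x\}$, let
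\[
(H\psi)(x)\doteq-\sum_{y\sim x}\psi(y)+V_x\psi(x).
\]
The $V_x$ are independent with a common density $\rho$. We assume that $\rho$ is strictly positive and $C^2$ on a compact interval $[v_-,v_+]$, and zero elsewhere. The uniform distribution is an example. This is the Anderson case of the model in \cite{ABPR}, with the disorder strength and the diagonal of the Laplacian absorbed into $V$. For a finite set $Q$, we denote by $\E_Q$ and $\PP_Q$ the integration over $(V_y)_{y\in Q}$ alone. An almost sure upper bound for $\E_Q$ remains true when $Q$ is enlarged.

\medskip\noindent\underline{(ii) Localization:} For $\Lambda\subset\Z^d$ let $H_\Lambda$ be the restriction of $H$ to $\ell^2(\Lambda)$. Let $G_\Lambda(x,y;z)$ be the kernel of $(H_\Lambda-z)^{-1}$, extended by zero. We denote by $\Xi$ the open set of energies having a neighborhood $I$ such that, for some $\theta\in(0,1)$,
\begin{equation}\label{loc}
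\E|G_\Lambda(x,y;z)|^\theta\leq C\e^{-c|x-y|},\qquad\Lambda\subset\Z^d,\quad\mathrm{Re}\,z\in I,\quad\mathrm{Im}\,z\neq0 .
\end{equation}
The exponent $\theta$ can be decreased at will. By \cite{ASFH}, $\Xi$ is the region of complete localization used in \cite{KLM}. If $\|\rho\|_\infty$ is small, that is, at strong disorder, then $\Xi=\R$ \cite{AM}.

\medskip\noindent\underline{(iii) Green function at the Fermi energy:} Fix $E\in\Xi$. By \eqref{loc}, $\E\|(H_\Lambda-E-i\eta)^{-1}\ee_x\|^\theta$ is bounded in $\eta$. By monotone convergence, almost surely $E$ is not an eigenvalue of $H_\Lambda$ and
\[
G_\Lambda\ee_x\doteq(H_\Lambda-E)^{-1}\ee_x\in\ell^2(\Lambda)
\]
is well defined for all $x\in\Lambda$. The kernel $G_\Lambda(x,y)$ is real and symmetric. It satisfies \eqref{loc} and the usual resolvent identities. We write $G\doteq G_{\Z^d}$. Since $H$ is bounded, $\|G\ee_x\|\geq c$.

\subsection{Conductivity Measure}

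\noindent\underline{(i) Velocity correlations:} Let $X_1$ be the multiplication by $x_1$, and $J\doteq i[H,X_1]$. There is a finite, positive, symmetric measure $\Phi$ on $\R^2$ with
\[
\Phi(B_1\times B_2)=\E\langle\ee_0,\one_{B_1}(H)J\one_{B_2}(H)J\ee_0\rangle ,
\]
see \cite[Section 3]{KLM}. For real $f,g\in C_c^\infty(\R)$,
\[
\E\langle\ee_0,i[f(H),X_1]\,i[g(H),X_1]\ee_0\rangle=\int\frac{(f(E_1)-f(E_2))(g(E_1)-g(E_2))}{(E_1-E_2)^2}\,\dd\Phi .
\]
For resolvents this is the cyclicity of the trace per unit volume, and the general case follows from \eqref{HS}. If $f$ and $g$ have disjoint supports, the identity reads
\begin{equation}\label{kernel}
\int\frac{f(E_1)g(E_2)}{(E_1-E_2)^2}\,\dd\Phi=-\frac12\sum_xx_1^2\,\E\big[f(H)(0,x)\,g(H)(0,x)\big].
\end{equation}

\noindent\underline{(ii) Kubo formula:} On positive frequencies, the conductivity measure at zero temperature and Fermi energy $E$ is \cite{KLM}
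\begin{equation}\label{kubo}
\Sigma_E(B)\doteq\pi\int\frac{\one[E_1\leq E<E_2]}{E_2-E_1}\,\one_B(E_2-E_1)\,\dd\Phi,\qquad B\subset(0,\infty).
\end{equation}
The in-phase conductivity $\sigma(\nu)$ is its formal density. At inverse temperature $\beta$ and chemical potential $\mu$, the numerator is replaced by $\mathfrak f(E_1)-\mathfrak f(E_2)$, where $\mathfrak f(E)\doteq(1+\e^{\beta(E-\mu)})^{-1}$. This gives
\begin{equation}\label{kubobeta}
\Sigma_{\beta,\mu}=\int_\R|\mathfrak f'(E)|\,\Sigma_E\,\dd E .
\end{equation}
We refer to \cite{KM,BPK} for the relation between this measure and the macroscopic linear response current.

\section{Main Results}\label{sec:main}

We first define the two quantities that enter the constant.

\begin{proposition}[Density of states and localization length]\label{prop:def}\mbox{}\newline
The density of states measure has a continuous density $n$ on $\Xi$. For every $E\in\Xi$ there is a norm $\gamma_E$ on $\R^d$ such that, almost surely,
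\[
\lim_{|x|\to\infty}\frac{-\ln|G(0,x)|}{\gamma_E(x)}=1 .
\]
\end{proposition}

\begin{proof}
Use Lemma \ref{lem:tails} (iii), Proposition \ref{prop:shape} and the Borel--Cantelli lemma.
\end{proof}

Thus $1/\gamma_E(\hat x)$ is the localization length in the direction $\hat x\in\mathbb S^{d-1}$. The norm has the symmetries of the lattice, and we set
\begin{equation}\label{const}
\mathfrak m(E)\doteq\frac{\pi}{4d}\,n(E)^2\int_{\mathbb S^{d-1}}\frac{\dd\hat x}{\gamma_E(\hat x)^{d+2}}=\frac{\pi(d+2)}4\,n(E)^2\int_{\{\gamma_E\leq1\}}x_1^2\,\dd x .
\end{equation}
By (A5) of the appendix and the continuity of $n$, we have $\mathfrak m(E)>0$ whenever $E\in\Xi$ lies in the interior $(v_--2d,v_++2d)$ of the spectrum.

\begin{theorem}[Mott's formula]\label{thm:plane}\mbox{}\newline
Let $d\leq2$ and $E\in\Xi$. For all $0\leq b_1<b_2<\infty$,
\[
\lim_{\nu\to0^+}\frac{\Sigma_E\big((b_1\nu,b_2\nu]\big)}{\nu^3(\ln\frac1\nu)^{d+1}}=\mathfrak m(E)\int_{b_1}^{b_2}\omega^2\,\dd\omega .
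\]
\end{theorem}

In the plane, and on every frequency band of fixed relative width, the theorem says that
\[
\sigma(\nu)\sim\frac\pi8\,n(E)^2\Big(\int_0^{2\pi}\ell(\phi)^4\,\dd\phi\Big)\,\nu^2\ln^3\frac1\nu,\qquad\ell(\phi)\doteq\frac1{\gamma_E(\cos\phi,\sin\phi)} .
\]

\begin{theorem}[Mott's constant in every dimension]\label{thm:all}\mbox{}\newline
Let $d$ be arbitrary and $E\in\Xi$. Then
\[
\lim_{h\to\infty}\limsup_{\nu\to0^+}\bigg|\frac1h\int_{(\e^{-h}\nu,\nu]}\frac{\Sigma_E(\dd\omega)}{\omega^3(\ln\frac1\omega)^{d+1}}-\mathfrak m(E)\bigg|=0 .
\]
Moreover, the ratio in Theorem \ref{thm:plane} stays bounded as $\nu\to0^+$. If $n(E)>0$, it also stays bounded away from zero.
\end{theorem}

Both theorems are proved in Section \ref{sec:end}. They carry over to thermal states, which are the states considered in \cite{ABPR}:

\begin{corollary}[Positive temperature]\label{cor:beta}\mbox{}\newline
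Assume that $\Xi=\R$. For all $\beta\in(0,\infty)$ and $\mu\in\R$, Theorems \ref{thm:plane} and \ref{thm:all} hold for $\Sigma_{\beta,\mu}$, with the strictly positive constant $\int|\mathfrak f'(E)|\,\mathfrak m(E)\,\dd E$.
\end{corollary}

\begin{proof}
Only energies in the spectrum contribute to \eqref{kubobeta}. On this compact set the bound \eqref{upper} below is uniform. Apply dominated convergence and Fatou's lemma.
\end{proof}

\section{Technical Proofs}\label{sec:proofs}

Throughout, $E\in\Xi$ is fixed. We set
\[
T(a,b)\doteq-\ln|G(a,b)|,\qquad T_x\doteq T(0,x),\qquad\hat V_y\doteq V_y-G(y,y)^{-1}.
\]
The variable $\hat V_y$ does not depend on $V_y$. It is the value of $V_y$ for which $E$ is an eigenvalue.

\subsection{Preliminary Estimates}\label{sec:prelim}

By the rank-one resolvent formula, $G(a,b)$ is a ratio of two affine functions of $V_y$, and
\begin{equation}\label{deriv}
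\partial_{V_y}G(a,b)=-G(a,y)G(y,b).
\end{equation}
The logarithmic derivative of such a ratio is $(V_y-p)^{-1}-(V_y-q)^{-1}$, where either term may be absent. Its moment of order $1/2$ is therefore bounded by a constant depending only on $\rho$.

\begin{lemma}[Conditional moment bounds]\label{lem:apriori}\mbox{}\newline
There is $\theta>0$ such that, almost surely, for all sites $a,b$ and $y\sim y'$, all integers $r\geq0$ and all $v\in\R$:
\begin{enumerate}
\item[(i)] $\E_{\{a,b\}}|G_\Lambda(a,b)|^\theta\leq C$;
\item[(ii)] $\E_{\Lambda_{r+1}(a)\cup\{b\}}|G(a,b)-G_{\Lambda_r(a)}(a,b)|^\theta\leq C\e^{-cr}$, and $\E_{\Lambda_{|a-b|}(a)}|G(a,b)|^\theta\leq C\e^{-c|a-b|}$;
\item[(iii)] $\E_{\Lambda_2(y)}|G(y,y')|^{-\theta}\leq C$;
\item[(iv)] $G(a,b)\neq0$ and $\E_{\{y\}}|G(a,y)G(y,b)/G(a,b)|^\theta\leq C$;
\item[(v)] $\E_{\Lambda_2(y)}|G(a,y)/G(a,y')|^{\pm\theta}\leq C$ and $\E_{\Lambda_2(y)}|G(y,y)|^{-\theta}\leq C$;
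\item[(vi)] $\E_{\Lambda_2(y)}|\hat V_y-v|^{-\theta}\leq C$.
\end{enumerate}
The bounds (i) and (ii) also hold uniformly for complex energies near $E$.
\end{lemma}

\begin{proof}
We decrease $\theta$ whenever H\"older's inequality is used. Assertion (i) is (A1). For $\Lambda=\Lambda_r(a)$,
\begin{equation}\label{geom}
G\ee_a-G_\Lambda\ee_a=\sum_{z\in\Lambda,\ z'\notin\Lambda,\ z\sim z'}G_\Lambda(a,z)\,G\ee_{z'} .
\end{equation}
With \eqref{loc} and (i) this gives the first bound in (ii). The second is the case $r=|a-b|-1$.

For (iii), let $Q$ consist of $y$ and its neighbors. The $Q\times Q$ block of $G$ is the inverse of $H_Q-E-W$. Each entry of $W$ is a sum of at most $4d^2$ values of $G_{Q^c}$ at sites of $\Lambda_2(y)$, and the row and column $y$ of $W$ vanish. By (i), $|\det(H_Q-E-W)|$ has a bounded fractional moment. The $(y,y')$ cofactor is affine in each $V_z$, $z\in Q\setminus\{y,y'\}$, and the product of these variables has coefficient $\pm1$. Since $\int|pv+q|^{-1/2}\rho(v)\dd v\leq C|p|^{-1/2}$, successive integrations bound the moment of order $-1/2$ of the cofactor. Cramer's rule gives (iii).

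By \eqref{deriv}, (iii) and induction along a path, no $G(a,b)$ vanishes. The ratio in (iv) is a logarithmic derivative, which proves (iv). Assertion (v) follows from (iii) and (iv). Finally, $\hat V_y-v$ is a ratio of affine functions of $V_{y'}$, with derivative $-G(y,y')^2/G(y,y)^2$. So $|\hat V_y-v|^{-1}$ is the modulus of a logarithmic derivative times $G(y,y)^2/G(y,y')^2$, and (vi) follows from (v).
\end{proof}

We shall need such bounds on the rare event that $T_x$ is close to a given value. The next lemma provides them.

\begin{lemma}[Local dependence of $T_x$]\label{lem:transfer}\mbox{}\newline
Let $Q$ be finite and $\bar T\doteq\E_QT_x$. Then $\E_Q\exp(|T_x-\bar T|/4|Q|)\leq C$. If $Y\geq0$ and $\E_QY^2\leq p$ almost surely, then
\[
\E\big[Y\e^{-|T_x-t|/R}\big]\leq C\sqrt p\;\E\,\e^{-|T_x-t|/R},\qquad t\in\R,\quad R\geq8|Q| .
\]
\end{lemma}

\begin{proof}
Replace the $V_y$, $y\in Q$, one at a time by independent copies $V'_y$. Each step changes $T_x$ by at most two terms $\pm\ln|(V_y-q)/(V'_y-q)|$, with $q$ independent of $V_y$ and $V_y'$. Moreover $\sup_q\E|V_y-q|^{1/2}\,\E|V_y-q|^{-1/2}<\infty$. Jensen's inequality gives the first claim. Consequently
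\[
\E_Q\big[Y\e^{-|T_x-t|/R}\big]\leq\e^{-|\bar T-t|/R}\,\E_Q\big[Y\e^{|T_x-\bar T|/R}\big]\leq C\sqrt p\,\e^{-|\bar T-t|/R},
\]
while $\E_Q\e^{-|T_x-t|/R}\geq c\,\e^{-|\bar T-t|/R}$, again by Jensen's inequality.
\end{proof}

\subsection{The Green Function as a Random Distance}\label{sec:shape}

\begin{lemma}[Approximate geodesics]\label{lem:geo}\mbox{}\newline
Let $\Theta\doteq(\ln L)^2$, and let $Q=\Lambda_r(x)$ with $r\leq L^2$. The following holds with $\PP_{\Lambda_{r+2}(x)}$-probability $1-O(L^{-\infty})$. For all $a,b\in Q\cup\{0\}$, $y\in Q$ and $y'\sim y$,
\begin{equation}\label{tri}
T(a,b)\leq T(a,y)+T(y,b)+\Theta,\qquad|T(a,y)-T(a,y')|\leq\Theta,\qquad|T(y,y)|\leq\Theta .
\end{equation}
If, in addition, $\Lambda_\ell(a)\subset Q$ and $|b-a|>\ell$, then there is $y$ with $|y-a|=\ell$ and
\begin{equation}\label{geo}
T(a,y)+T(y,b)\leq T(a,b)+2\Theta .
\end{equation}
\end{lemma}

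\begin{proof}
Lemma \ref{lem:apriori} and a union bound give \eqref{tri}. Green's identity on $\Lambda=\Lambda_\ell(a)$ reads
\[
G(a,b)=\sum_{y\in\Lambda,\ y'\notin\Lambda,\ y\sim y'}\big(G(a,y)G(y',b)-G(a,y')G(y,b)\big).
\]
By \eqref{tri}, each product is at most $\e^\Theta|G(a,y)G(y,b)|$ in modulus. There are fewer than $\e^\Theta$ products when $L$ is large.
\end{proof}

\begin{proposition}[Approximation by a norm]\label{prop:shape}\mbox{}\newline
There are a norm $\gamma=\gamma_E$ and constants $\alpha\in(0,1)$ and $C_0$ such that, almost surely,
\[
\PP_{\Lambda_{C_0L}(a)}\big(|T(a,b)-\gamma(a-b)|>L^{1-\alpha}\big)=O(L^{-\infty}),\qquad|a-b|\leq L,
\]
with deterministic constants.
\end{proposition}

\begin{proof}
The case $a=b$ is contained in \eqref{tri}. Let $0<|x|\leq L$ and $\varepsilon\doteq1/(12d+8)$. In this proof, an event is called typical if it has probability $1-O(L^{-\infty})$.

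\medskip\noindent\underline{Step 1: Chains.} Typically, Lemma \ref{lem:geo} applies in $\Lambda_{L^2}$ and, by \eqref{loc} and \eqref{tri},
\begin{equation}\label{rough}
c|a-b|-\Theta\leq T(a,b)\leq C\Theta(1+|a-b|),\qquad a,b\in\Lambda_{L^2}.
\end{equation}
Let $\lfloor L^\varepsilon\rfloor\leq\ell\leq L$. Starting from $0$, apply \eqref{geo} with $b=x$ until $x$ is within distance $\ell$, and then jump to $x$. Every step but the last decreases $T(\cdot,x)$ by at least $c\ell/2$. We obtain distinct sites $0=y_0,\dots,y_k=x$ with $|y_i-y_{i-1}|\leq\ell$ and
\begin{equation}\label{chain}
\sum_{i=1}^kT(y_{i-1},y_i)\leq T_x+2k\Theta,\qquad k\leq1+\frac{C(T_x+\Theta)}\ell\leq k_0\doteq\frac{C'\Theta L}\ell .
\end{equation}
In particular the chain stays well inside $\Lambda_{L^2}$.

\medskip\noindent\underline{Step 2: Concentration.} Take $\ell=\lfloor L^\varepsilon\rfloor$. Let $\tilde T(a,b)$ be $-\ln|G_{\Lambda_{\ell^2}(a)}(a,b)|$, truncated to $[-\ell^2,\ell^2]$. By \eqref{rough} and Lemma \ref{lem:apriori} (ii), typically $|\tilde T(a,b)-T(a,b)|\leq1$ for all $a,b\in\Lambda_{L^2}$ with $|a-b|\leq\ell$. Let $Z$ be the minimum of $\sum_i\tilde T(y_{i-1},y_i)$ over chains of distinct sites from $0$ to $x$, with at most $k_0$ steps, each of length at most $\ell$. By \eqref{tri} and \eqref{chain}, typically $|Z-T_x|\leq3k_0\Theta$.

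The sum along a minimizing chain depends on at most $CL\ell^{2d}$ potential values. Each of them enters at most $C\ell^{2d}$ terms, and each term varies by at most $2\ell^2$. So (A4) applies with $\varsigma^2=CL\ell^{6d+4}\leq CL^{3/2}$. Typically, then, $Z$ is within $L^{4/5}$ of its median. Since $\E T_x^2\leq CL^2$ by Lemma \ref{lem:apriori} (i) and (v), we conclude that
\begin{equation}\label{conc}
\PP\big(|T_x-\E T_x|>L^{1-\varepsilon/2}\big)=O(L^{-\infty}).
\end{equation}

\noindent\underline{Step 3: The mean.} Let $m(x)\doteq\E T_x+C_1$ with $C_1$ large. By Lemma \ref{lem:apriori} (iv), $m$ is subadditive. It is even, and $c|x|\leq m(x)\leq C|x|$ for $x\neq0$, the lower bound coming from \eqref{loc} and Jensen's inequality. For $\xi\in\R^d$ put
\[
\gamma_\ell(\xi)\doteq\min\Big\{\sum_{y\in\Lambda_\ell\setminus\{0\}}p_y\,m(y):\ p_y\geq0,\ \sum_yp_y\,y=\xi\Big\}.
\]
This is the largest norm bounded by $m$ on $\Lambda_\ell\setminus\{0\}$. As $\ell\to\infty$, it decreases to a norm $\gamma$, and $\gamma\leq m$. The minimum is attained with at most $d$ non-zero coefficients. Rounding them down and using subadditivity gives $m(x)\leq\gamma_\ell(x)+C\ell$.

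Now let $\ell<|x|\leq\ell^2$ with $\ell$ large. Choose a realization for which Step 1 works with $L=\ell^2$, the estimate in \eqref{conc} holds at scale $\ell$ for all pairs in $\Lambda_{L^2}$ at distance at most $\ell$, and it holds at scale $|x|$ for $T_x$. Then $k\leq C|x|/\ell$ in \eqref{chain}, and
\[
\gamma_\ell(x)\leq\sum_im(y_i-y_{i-1})\leq m(x)+C|x|\ell^{-\varepsilon/2}\leq(1+C\ell^{-\varepsilon/2})\,m(x).
\]
Hence $\gamma_\ell\leq(1+C\ell^{-\varepsilon/2})\gamma_{\ell^2}$. Iteration gives $\gamma_\ell\leq(1+C\ell^{-\varepsilon/2})\gamma$. With $\ell=\lfloor\sqrt L\rfloor$ we find $0\leq m(x)-\gamma(x)\leq CL^{1-\varepsilon/4}$ for $|x|\leq L$.

\medskip\noindent\underline{Step 4: Conditioning.} So typically $|T(a,b)-\gamma(a-b)|\leq CL^{1-\varepsilon/4}$. Let $\Lambda=\Lambda_{C_0L-1}(a)$ with $C_0$ large. By Lemma \ref{lem:apriori} (ii), $|G(a,b)-G_\Lambda(a,b)|\leq\e^{-\gamma(a-b)-L}$ with probability $1-O(L^{-\infty})$, both under $\PP$ and under $\PP_{\Lambda_{C_0L}(a)}$. The law of $G_\Lambda(a,b)$ is the same under these two measures. The claim follows with $\alpha=\varepsilon/5$.
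\end{proof}

\subsection{Volume of Thin Shells}\label{sec:shell}

Define
\[
F(t)\doteq\sum_x|x|_2^2\,\PP(T_x\leq t),\qquad\mathfrak v\doteq(d+2)\int_{\{\gamma\leq1\}}|x|_2^2\,\dd x,\qquad\kappa\doteq\alpha/6 .
\]
Proposition \ref{prop:shape} for $|x|\leq Ct$, and \eqref{loc} for the other $x$, give
\begin{equation}\label{ball}
F(t)=\frac{\mathfrak v}{d+2}\,t^{d+2}+O(t^{d+2-\alpha}),\qquad t\geq1 .
\end{equation}
This only resolves shells thicker than $t^{1-\alpha}$. To go further we show that $F$ is almost concave on every scale.

\begin{lemma}[Approximate concavity]\label{lem:concave}\mbox{}\newline
Let $h$ be large, $r\doteq h^{1+\kappa}$, $R\doteq r^{d+1}$ and $s\in\R$. Write $\partial_hF(s)\doteq(F(s+h)-F(s))/h$. Then
\[
(1-Ch^{-\kappa})\,\partial_{2h}F(s+h)-\frac{C\mathcal R}h\leq\partial_hF(s)\leq(1+Ch^{-\kappa})\,\partial_{2h}F(s-2h)+\frac{C\mathcal R}h,
\]
where $\mathcal R=Cr^{d+2}+O(r^{-\infty})\int\e^{-|t-s|/R}\,\dd F(t)$.
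\end{lemma}

\begin{proof}
Put $\delta\doteq r^{1-\alpha/3}$, so that $\delta\leq h^{1-\kappa}$.

\medskip\noindent\underline{Step 1: A local good event.} Let $|x|>C_2r$ and $Q_x\doteq\Lambda_{C_2r}(x)$, with $C_2$ large. Call $x$ good if:
\begin{enumerate}
\item[(a)] $T_x\leq T_y+\gamma(x-y)+\delta$ whenever $\gamma(x-y)\leq3r$;
\item[(b)] for every $t\in[0,2r]$ there is $y$ with $T_y\leq T_x-t$ and $\gamma(x-y)\leq t+\delta$.
\end{enumerate}
We claim that $\PP_{Q_x}(x\text{ is not good})=O(r^{-\infty})$. Property (a) follows from \eqref{tri} and Proposition \ref{prop:shape}. For (b), start at $y_0=x$ and apply \eqref{geo} repeatedly, with $b=0$ and $\ell=\lfloor\sqrt r\rfloor$. By Proposition \ref{prop:shape} at scale $\ell$,
\[
T_{y_{i-1}}-T_{y_i}\geq(1-C\ell^{-\alpha})\,\gamma(y_i-y_{i-1}).
\]
Stop when the sum of the right-hand sides first reaches $t$. The $\gamma$-length of the chain is then at most $t+Cr\ell^{-\alpha}+C\ell\leq t+\delta$.

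\medskip\noindent\underline{Step 2: Comparison with parallel sets.} Let $s_0\doteq s-r$. Let $D(\xi)$ be the $\gamma$-distance from $\xi\in\R^d$ to the finite random set $A\doteq\{y:T_y\leq s_0\}$. Let $\varpi$ be equal to $\max(|x|_2,r)^2$ on the unit cell centered at $x\in\Z^d$, and
\[
W(t)\doteq\E\int\varpi(\xi)\,\one[D(\xi)\leq t]\,\dd\xi .
\]
We show that
\begin{equation}\label{compare}
W(t-2\delta)-\mathcal R\leq F(s_0+t)\leq W(t+2\delta)+\mathcal R,\qquad r/2\leq t\leq2r .
\end{equation}
The sites with $|x|\leq C_2r$ contribute $O(r^{d+2})$. Consider any other site $x$.

If $T_x\leq s_0+t$ and $D(x)>t+\delta$, then $x$ is not good and $s_0<T_x\leq s_0+2r$. By Lemma \ref{lem:transfer}, the expected weight of these sites is at most $\mathcal R$. This gives the upper bound.

If $D(x)\leq t-\delta$ and $T_x>s_0+t$, then $x$ is not good, and $T_y\leq s_0<T_x$ for some $y$ with $\gamma(x-y)\leq3r$. The indicator of this event is at most $Y\e^{-|T_x-s_0|/R}$, where
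\[
Y\doteq\one[x\text{ is not good}]\sum_{y:\,\gamma(x-y)\leq3r}\e^{|T_x-T_y|/R}.
\]
Lemma \ref{lem:apriori} (v) and Jensen's inequality along a path give $\E_{Q_x}\e^{4|T_x-T_y|/R}\leq C$. So $\E_{Q_x}Y^2=O(r^{-\infty})$, and Lemma \ref{lem:transfer} gives the lower bound.

\medskip\noindent\underline{Step 3: Kneser's argument.} Assign each $\xi$ to its $\gamma$-nearest point of $A$, breaking ties by a fixed order. By the triangle inequality, the cell $\mathcal V_y$ of $y\in A$ is star-shaped about $y$. In polar coordinates for $\gamma$, Lebesgue measure is $t^{d-1}\dd t\,\mu(\dd\zeta)$, with $\mu$ carried by $\{\gamma=1\}$. Thus $W$ has the density
\[
W'(t)=t^{d-1}\,\E\sum_{y\in A}\int\varpi(y+t\zeta)\,\one[y+t\zeta\in\mathcal V_y]\,\mu(\dd\zeta).
\]
The indicator is non-increasing in $t$. Hence $W'(t')\leq(1+Ch^{-\kappa})W'(t)$ for $r-4h\leq t\leq t'\leq r+4h$. Since $\delta\leq h^{1-\kappa}$, it follows that
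\begin{align*}
W(r+h+2\delta)-W(r-2\delta)&\leq\tfrac12(1+Ch^{-\kappa})\big(W(r-2\delta)-W(r-2h+2\delta)\big),\\
W(r+3h+2\delta)-W(r+h-2\delta)&\leq2(1+Ch^{-\kappa})\big(W(r+h-2\delta)-W(r+2\delta)\big).
\end{align*}
Inserting \eqref{compare} proves the lemma.
\end{proof}

\begin{proposition}[Shells of bounded thickness]\label{prop:shell}\mbox{}\newline
For all $h\geq1$ and $s\geq h^{1+2\kappa}$, we have $|\partial_hF(s)-\mathfrak v\,s^{d+1}|\leq Ch^{-\kappa}s^{d+1}$.
\end{proposition}

\begin{proof}
As $F$ is monotone, it suffices to treat large $h$. For $S\geq1$ put
\[
\Delta_h(s)\doteq|s^{-d-1}\partial_hF(s)-\mathfrak v|,\qquad\mathcal D(h)\doteq\sup_{s\geq h^{1+2\kappa}}\frac{\Delta_h(s)}{1+s/S}.
\]
By \eqref{ball}, $\Delta_h(s)\leq C(h/s+s^{1-\alpha}/h)$. Therefore $\mathcal D(h)$ is finite and tends to $0$ as $h\to\infty$ at fixed $S$. Also $\Delta_h(s)\leq Ch^{-\kappa}$ for $h^{1+2\kappa}\leq s\leq8h^{1+2\kappa}$.

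For larger $s$ we use Lemma \ref{lem:concave}. Both $s-2h$ and $s+h$ exceed $(2h)^{1+2\kappa}$, and $r^{d+2}\leq h^{1-\kappa}s^{d+1}$. Cover $[(2h)^{1+2\kappa},\infty)$ by intervals of length $2h$, and use \eqref{ball} on the rest of the line. This gives
\[
\int\e^{-|t-s|/R}\,\dd F(t)\leq r^C\,(1+\mathcal D(2h))\,(1+s/S)\,s^{d+1}.
\]
Altogether $\mathcal D(h)\leq(1+Ch^{-\kappa})\mathcal D(2h)+Ch^{-\kappa}$, with $C$ independent of $S$. Iteration yields $\mathcal D(h)\leq Ch^{-\kappa}$. Let $S\to\infty$.
\end{proof}

\subsection{Distribution of Tunnelling Amplitudes}\label{sec:ampl}

For a family $Y=(Y_x)$ of non-negative random variables, or of events, define
\[
\M_t(Y)\doteq(1+|t|)^{-d-1}\sum_x|x|_2^2\,\E\big[Y_x;\,|T_x-t|\leq1\big],\qquad t\in\R .
\]
By Proposition \ref{prop:shell}, $\M_t$ is a measure on pairs $(x,V)$ whose mass is bounded uniformly in $t$. Lemma \ref{lem:transfer} with $R=8q$ then gives
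\begin{equation}\label{star}
|Q_x|\leq q\ \text{ and }\ \E_{Q_x}Y_x^2\leq p\ \text{ for all }x\quad\Longrightarrow\quad\M_t(Y)\leq Cq^{d+2}\sqrt p .
\end{equation}
Let $w_a\doteq\rho(\hat V_a)$. Let $w_a^{(r)}$ be defined in the same way, with $G_{\Lambda_r(a)}$ in place of $G$. Let $R_a$ be the least integer $j\geq1$ such that $|G(a,b)|\leq|a-b|^{-4}$ whenever $|a-b|\geq j$.

\begin{lemma}[Tail bounds on a shell]\label{lem:tails}\mbox{}\newline
Uniformly in $t$ and in the site $a$, which may depend on $x$:
\begin{enumerate}
\item[(i)] $\M_t(\|G\ee_a\|>M)\leq CM^{-c}$ and $\M_t(R_a>j)\leq C\e^{-cj}$;
\item[(ii)] $\M_t\big(\|G\ee_a-G_{\Lambda_r(a)}\ee_a\|+|w_a-w_a^{(r)}|>C\e^{-cr}\big)\leq C\e^{-cr}$, and likewise for $\PP$.
\end{enumerate}
Moreover, (iii) the density of states is continuous on $\Xi$, and $n(E)=\E w_0$.
\end{lemma}

\begin{proof}
A vector of norm larger than $M$ has, at some site $b$, an entry larger than $cM(1+|a-b|)^{-d}$ in modulus. For each $b$, apply Lemma \ref{lem:apriori} (ii), Markov's inequality and \eqref{star} in the cube of radius $1+\max(r,|a-b|)$ about $a$, with $r=0$ for (i). Summing over $b$ gives (i) and the part of (ii) concerning $G\ee_a$.

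By Lemma \ref{lem:apriori} (ii), (v) and (vi), with $\PP_{\Lambda_{r+2}(a)}$-probability at least $1-C\e^{-cr}$, the number $\hat V_a$ is within $\e^{-c'r}$ of its finite-volume version and farther than this from $v_\pm$. As $\rho$ is Lipschitz on $[v_-,v_+]$, this completes (ii).

For $\mathrm{Im}\,z>0$ write $G(0,0;z)=(V_0-\hat V_0(z))^{-1}$. Then $\pi^{-1}\E\,\mathrm{Im}\,G(0,0;z)=\E\tilde\rho(\hat V_0(z))$, where $\tilde\rho$ is the Poisson integral of $\rho$. By Lemma \ref{lem:apriori} (ii), $\hat V_0(z)\to\hat V_0$ in probability as $z\to E$. Almost surely $\hat V_0\neq v_\pm$. So the Poisson integral of the density of states measure extends continuously to $\Xi$, with boundary value $\E w_0$.
\end{proof}

The tunnelling amplitude between $0$ and $x$ will turn out to be
\[
\tau_x\doteq\frac{|G(0,x)|}{\|G\ee_0\|\,\|G\ee_x\|}.
\]
With $\hat T_x\doteq-\ln(2\tau_x)$, we define measures on $\R$ by
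\[
U(B)\doteq\sum_xx_1^2\,\E\big[w_0w_x;\,\hat T_x\in B\big],\qquad U_s(B)\doteq s^{-d-1}U(s+B).
\]
By symmetry, $x_1^2$ may be replaced by $|x|_2^2/d$. We denote by $U_\infty$ any vague limit point of $U_s$ as $s\to\infty$. We also set $\mathfrak u\doteq n(E)^2\mathfrak v/d$, so that $\mathfrak m(E)=\pi\mathfrak u/4$.

\begin{proposition}[Renewal theorem for long windows]\label{prop:window}\mbox{}\newline
We have $U([t,t+1])\leq C(1+|t|)^{d+1}$ for all $t$. As $h\to\infty$, $h^{-1}U_\infty((t,t+h])\to\mathfrak u$, uniformly in $t$ and in the limit point.
\end{proposition}

\begin{proof}
Suppose that a family $(Z_x)$ satisfies $\M_t(|Z_x-T_x|\geq j)\leq C'\e^{-c'j}$ for all $t$ and $j$. Splitting according to the integer part of $T_x-t$, we get, for $K\geq0$,
\begin{align}
\sum_x|x|_2^2\,\PP\big(|Z_x-t|\leq1,\ |Z_x-T_x|\geq K\big)&\leq C''\e^{-c''K}(1+|t|)^{d+1},\label{far}\\
\sum_x|x|_2^2\,\PP\big(t\text{ lies between }T_x\text{ and }Z_x\big)&\leq C''(1+|t|)^{d+1}.\label{between}
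\end{align}
This applies to $Z_x=\hat T_x$, by Lemma \ref{lem:tails} (i) and because $\|G\ee_a\|\geq c$. The first claim is \eqref{far} with $K=0$. By Lemma \ref{lem:transfer} and \eqref{star}, the two bounds also apply, with constants depending on $r$, to $\bar T_x\doteq\E_{\Lambda_r\cup\Lambda_r(x)}T_x$.

In $h^{-1}U_s((0,h])$, with $s$ large, replace $\hat T_x$ by $T_x$, then $w_0w_x$ by $w_0^{(r)}w_x^{(r)}$, and then $T_x$ by $\bar T_x$. By \eqref{between} and Lemma \ref{lem:tails} (ii), the total error is at most $C\e^{-cr}+C_r/h$. For $|x|>2r$ the variables $w_0^{(r)}$, $w_x^{(r)}$ and $\bar T_x$ are independent, so the weights factor out. Replace $\bar T_x$ by $T_x$ again. Proposition \ref{prop:shell} and Lemma \ref{lem:tails} (ii), (iii) give
\[
\limsup_{s\to\infty}\big|h^{-1}U_s((0,h])-\mathfrak u\big|\leq C\e^{-cr}+C_r/h+Ch^{-\kappa}.
\]
Let $h\to\infty$ and then $r\to\infty$. In passing to $U_\infty$, the endpoints of the window contribute $O(1/h)$.
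\end{proof}

\subsection{A Mermin--Wagner Argument}\label{sec:MW}

Proposition \ref{prop:window} still allows $U_\infty$ to oscillate. In this subsection $d\leq2$, and we prove:

\begin{theorem}[Renewal theorem]\label{thm:renewal}\mbox{}\newline
If $d\leq2$, then $U_s$ converges vaguely to $\mathfrak u$ times Lebesgue measure as $s\to\infty$.
\end{theorem}

Given $x$, write $u_y\doteq G(y,x)$, so that $T_x=-\ln|u_0|$. We shall multiply $u$ by a slowly varying function and adjust the potential accordingly. The cost of doing this at a site $y$ is controlled by
\[
B_y\doteq1+\frac1{(V_y-v_-)(v_+-V_y)}+\sum_{z\sim y}\frac{u_z^2}{u_y^2}+\|G\ee_y\|^2 .
\]
By Lemmata \ref{lem:apriori} (v) and \ref{lem:tails} (i), together with \eqref{star},
\begin{equation}\label{Btail}
\M_t(B_y>M)\leq CM^{-c}.
\end{equation}
This tail is too heavy for the moments that we need. However, the sites where $B_y$ is large form small clusters, which can be avoided. Fix $\varepsilon>0$, small compared with the exponents $c$ in \eqref{Btail} and in \eqref{single} below. Let $\mathcal C_a(M)$ be the event that some nearest-neighbor path leads from $a$ to distance at least $M^\varepsilon/2$, and each of its edges has an endpoint $y$ with $B_y\geq M$.

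\begin{lemma}[Bad clusters are small]\label{lem:cluster}\mbox{}\newline
We have $\M_t(\mathcal C_a(M))=O(M^{-\infty})$, uniformly in $a$ and $t$.
\end{lemma}

\begin{proof}
Let $L\doteq\lfloor M^{\varepsilon/4}\rfloor$ and $Q\doteq\Lambda_{M^\varepsilon}(a)$. Define $B_y^L$ like $B_y$, with $\|G\ee_y\|^2$ replaced by $\sum_{z\in\Lambda_L(y)}G(y,z)^2$. By Lemma \ref{lem:apriori} (ii) and (v),
\begin{equation}\label{single}
\PP_{\Lambda_L(y)}(B_y^L\geq M')\leq C(M')^{-c},\qquad M'>0 .
\end{equation}
Fix an integer $K$ and let $M$ be large. By Lemma \ref{lem:tails} (i), we may assume that $R_y\leq L$ on $Q$, and then $B_y\leq B_y^L+C$. On $\mathcal C_a(M)$ there are thus $K$ sites within distance $M^\varepsilon/2+1$ of $a$, at mutual distances at least $L^3$, at which $B^L\geq M/2$. There are at most $C_KM^{2\varepsilon K}$ such tuples $(y_1,\dots,y_K)$. We show by induction on $K$ that, for each of them and all $M'>0$,
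\begin{equation}\label{Kwise}
\PP_Q\big(B^L_{y_j}\geq M'\text{ for all }j\big)\leq C_K(M')^{-cK}+O(M^{-\infty}),
\end{equation}
with the exponent $c$ of \eqref{single}. Since $2\varepsilon<c$ and $K$ is arbitrary, the lemma then follows from \eqref{star}.

Split the event in \eqref{Kwise} according to the index $i$ for which $|u_{y_i}|$ is smallest. Let $V'$ arise from $V$ by resampling the potential in $\Lambda_L(y_i)$, and let $G'$ and $u'$ be the corresponding objects. By Lemma \ref{lem:apriori} (ii) and (v), the following bounds hold with conditional probability $1-O(M^{-\infty})$:
\begin{align*}
\e^{-L^2}\leq|u_z/u_{y_j}|&\leq\e^{L^2}&&\text{for all }j\text{ and }z\in\Lambda_L(y_j),\\
|G(z,b)|+|G'(z,b)|&\leq\e^{-c'L^3}&&\text{for }j\neq i,\ z\in\Lambda_L(y_j),\ b\in\Lambda_L(y_i).
\end{align*}
Now $G'-G=-G'(V'-V)G$ and $|u_{y_i}|\leq|u_{y_j}|$. For $j\neq i$ and $z\in\Lambda_L(y_j)$, it follows that both $|u'_z/u_z-1|$ and $|G'(z,y_j)-G(z,y_j)|$ are at most $\e^{-c'L^3/2}$. Hence $B^L_{y_j}(V')\geq M'/2$ for all $j\neq i$.

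Given the potential outside $\Lambda_L(y_i)$, the configurations $V$ and $V'$ are independent. By \eqref{single}, the index $i$ therefore contributes at most
\[
\min\{1,C(M')^{-c}\}\,\PP_Q\big(B^L_{y_j}\geq M'/2\text{ for all }j\neq i\big)+O(M^{-\infty}).
\]
This proves \eqref{Kwise}.
\end{proof}

\begin{proposition}[Asymptotic convexity]\label{prop:MW}\mbox{}\newline
Fix $r_0$. Let $Y_x\geq0$ and $Z_x$ be uniformly bounded functions of the potential in $\Lambda_{r_0}\cup\Lambda_{r_0}(x)$. For every non-negative $\varphi\in C_c^\infty(\R)$,
\[
\liminf_{s\to\infty}\,s^{-d-1}\sum_x|x|_2^2\,\E\big[Y_x\,\varphi''(T_x+Z_x-s)\big]\geq0 .
\]
\end{proposition}

\begin{proof}
Let $r$ be a large integer and $Q\doteq\Lambda_r$. The sites with $|x|\leq2r$ do not contribute to the limit, so assume $|x|>2r$.

\medskip\noindent\underline{Step 1: The solution as integration variable.} Fix the potential outside $Q$. By the Schur complement formula, $u=(u_y)_{y\in Q}$ solves $(V_Q+K_0)u=k_0$. Here $V_Q$ is the diagonal matrix of the potential, while the matrix $K_0$ and the vector $k_0$ depend only on the exterior. The $Q\times Q$ block of $G$ is $(V_Q+K_0)^{-1}$. The potential is recovered from $u$ by $V_y=(k_0-K_0u)_y/u_y$. In particular,
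\begin{equation}\label{Vofu}
V_y=E+\sum_{z\sim y}u_z/u_y,\qquad|y|<r,
\end{equation}
while for $|y|=r$ the value $V_y$ depends only on the $u_z$ with $|z|\geq r-1$. Differentiating the equation gives
\[
\prod_{y\in Q}\dd V_y=|\det(V_Q+K_0)|\prod_{y\in Q}\frac{\dd u_y}{|u_y|}.
\]

We enlarge the probability space by independent variables $\eta_y$, $y\in Q$, with density $\chi(\eta)$ proportional to $(1-\eta^2)_+^3$. Put $\xi_y\doteq\ln B_y+\eta_y$. With respect to $\prod_y\dd\xi_y\,\dd u_y/|u_y|$, the pair $(u,\xi)$ has the density
\[
p(u,\xi)=|\det(V_Q+K_0)|\prod_{y\in Q}\rho(V_y)\,\chi(\xi_y-\ln B_y).
\]
For fixed $\xi$, this is a $C^2$ function on $(\R\setminus\{0\})^Q$. Indeed, $\max_yB_y\to\infty$ when some $V_y$ approaches $v_\pm$ or the determinant approaches zero. So $p$ vanishes identically near such points.

\medskip\noindent\underline{Step 2: A profile determined by $\xi$.} Call $\xi$ admissible if $\max_y\xi_y\leq(3\varepsilon)^{-1}\ln r$. If $\xi$ is not admissible, then $\max_QB_y\geq r^{1/(3\varepsilon)}/\e$. By \eqref{Btail}, this event has $\M_t$-measure at most $C/r$.

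Let $\xi$ be admissible. For an integer $j\geq1$, a $j$-cluster is a connected component, with at least two sites, of the graph on $Q$ formed by the edges $y\sim z$ with $\max(\xi_y,\xi_z)\geq j$. It is called small if its diameter is at most $\e^{\varepsilon j}$. Any two clusters are nested or disjoint. Hence the maximal small clusters and the remaining single sites partition $Q$ into blocks, each of diameter at most $r^{1/3}$.

Let $\phi^0_y$ be $\ln(r/2|y|)/\ln(\sqrt r/2)$, truncated to $[0,1]$. Let $\phi_y$ be the minimum of $\phi^0$ over the block of $y$, and $\phi=0$ outside $Q$. Then $\phi=1$ on $\Lambda_{r_0+1}$, and $\phi_y=0$ for $|y|\geq r/2$. We bound $g_a\doteq\max_{z\sim a}|\phi_z-\phi_a|$ by a quantity that does not depend on $\eta$.

If a small $j$-cluster meets $\Lambda_1(a)$, then $B_z\geq\e^{j-1}$ for some $z\in\Lambda_2(a)$. So the blocks meeting $\Lambda_1(a)$ have diameter at most $C\max_{\Lambda_2(a)}B_z^\varepsilon$.

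Next, let $M_a\geq1$ be the supremum of the numbers $\e^j$, $j=0,1,\dots$, for which $\mathcal C_a(\e^j)$ occurs. Suppose that $g_a\neq0$ and $j\doteq\lfloor\xi_a\rfloor\geq1$. The $j$-cluster of $a$ contains all neighbors of $a$, so it is not small. Then $\mathcal C_a(\e^{j-1})$ occurs, and $B_a\leq\e^{j+2}\leq\e^3M_a$. The bound $B_a\leq\e^3M_a$ is also true if $\xi_a<1$. Therefore
\begin{equation}\label{ghat}
g_a\leq\hat g_a\doteq\frac{C\,\one[B_a\leq\e^3M_a]}{(|a|+\sqrt r)\ln r}\,\max_{z\in\Lambda_2(a)}B_z^\varepsilon .
\end{equation}

\noindent\underline{Step 3: Integration by parts.} At fixed admissible $\xi$, consider the flow $u_y\mapsto\e^{t\phi_y}u_y$, and denote derivatives in $t$ by dots. The flow preserves $\prod\dd u_y/|u_y|$ and decreases $T_x$ at unit speed. It does not change the potential on $\Lambda_{r_0}$ or on $\{|y|=r\}$. In particular it leaves $Y_x$ and $Z_x$ unchanged.

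Let $\mathcal L\doteq\ln p$. We have $\ddot p\geq p\ddot{\mathcal L}$ where $p>0$, and $\ddot p\geq0$ where $p=0$. Integrate by parts twice along each orbit, and then integrate over the orbits and over $\xi$. This gives
\begin{equation}\label{pfister}
\E\big[Y_x\varphi''(T_x+Z_x-s);\,\xi\text{ admissible}\big]\geq-\E\big[Y_x\varphi(T_x+Z_x-s)\,|\ddot{\mathcal L}|;\,\xi\text{ admissible}\big].
\end{equation}

\noindent\underline{Step 4: The second derivative.} Put $\Gamma_a\doteq B_aR_a^4$ and $\Upsilon(z)\doteq(1+|z|)^{-4}$, which is summable. By \eqref{Vofu} and the definition of $R_a$,
\[
|\dot V_a|\leq CB_a^{1/2}g_a,\qquad|\ddot V_a|\leq CB_a^{1/2}g_a^2,\qquad|G(a,y)|\leq C\Gamma_a\Upsilon(a-y).
\]
The second derivative of $\ln\rho(V_a)$ is thus $O(B_ag_a^2)$. That of $\ln|\det(V_Q+K_0)|$ is
\[
\sum_a\ddot V_aG(a,a)-\sum_{a,b}\dot V_a\dot V_bG(a,b)^2=O\Big(\sum_aB_a^2g_a^2\Big),
\]
where we used $2|\dot V_a\dot V_b|\leq\dot V_a^2+\dot V_b^2$. For $\psi_y\doteq G\ee_y$ we have
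\[
\dot\psi_y=-\sum_a\dot V_aG(y,a)\psi_a,\qquad\ddot\psi_y=-\sum_a\ddot V_aG(y,a)\psi_a+2\sum_{a,b}\dot V_a\dot V_bG(y,a)G(a,b)\psi_b .
\]
Let $\beta_a\doteq\Gamma_a^2\hat g_a\one[a\in Q]$. Differentiating the terms of $B_y$ one by one, we find
\[
\Big(\frac{\dot B_y}{B_y}\Big)^2+\frac{|\ddot B_y|}{B_y}\leq C\big(B_y^3g_y^2+\|\dot\psi_y\|^2+\|\ddot\psi_y\|\big)\leq C\Big((\Upsilon*\beta)^2+\Upsilon*\beta^2+\Upsilon*\big(\beta\,(\Upsilon*\beta)\big)\Big)_y .
\]
The right-hand side does not depend on $\eta$. By Young's inequality, its sum over $y$ is at most $C\sum_a\beta_a^2$. The second derivative of $\ln\chi(\xi_y-\ln B_y)$ is bounded by the left-hand side times $|(\ln\chi)'(\eta_y)|+|(\ln\chi)''(\eta_y)|$, and this factor has finite mean. Hence the average of $|\ddot{\mathcal L}|\,\one[\xi\text{ admissible}]$ over $\eta$ is at most
\[
C\sum_a\beta_a^2\leq\frac C{(\ln r)^2}\sum_{a\in Q}\frac{M_a^4R_a^{16}\max_{z\in\Lambda_2(a)}B_z^{2\varepsilon}}{(|a|+\sqrt r)^2}.
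\]

\noindent\underline{Step 5: Conclusion.} By Lemmata \ref{lem:tails} and \ref{lem:cluster}, all $\M_t$-moments of $R_a$ and $M_a$ are uniformly bounded. By \eqref{Btail} and H\"older's inequality, the numerator above has bounded $\M_t$-integral. Since $d\leq2$, we have $\sum_{a\in Q}(|a|+\sqrt r)^{-2}\leq C\ln r$. On the support of $\varphi(T_x+Z_x-s)$, the difference $T_x-s$ is bounded. Summing \eqref{pfister} over $x$, we conclude that the lower limit in the proposition is at least $-C'/\ln r-C'/r$, with $C'$ independent of $r$. Let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:renewal}]
Let $Z'_x\doteq\ln(\frac12\|G_{\Lambda_{r_0}}\ee_0\|\,\|G_{\Lambda_{r_0}(x)}\ee_x\|)$. Apply Proposition \ref{prop:MW} with
\[
Z_x=Z'_x\,\one[|Z'_x|\leq K],\qquad Y_x=w_0^{(r_0)}w_x^{(r_0)}\,\one[|Z'_x|\leq K].
\]
We compare $Y_x\varphi''(T_x+Z_x-s)$ with $w_0w_x\varphi''(\hat T_x-s)$ in the normalized sum. The event $|\hat T_x-T_x|\geq K-1$ contributes $O(K\e^{-cK})$ to each, by \eqref{far} and Lemma \ref{lem:tails} (i). On its complement the difference contributes $O(K\e^{-cr_0})$, by Lemma \ref{lem:tails} (ii). Letting $r_0\to\infty$ and then $K\to\infty$, we obtain $\int\varphi''\dd U_\infty\geq0$ for all non-negative $\varphi\in C_c^\infty(\R)$.

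Thus $U_\infty$ has a convex density. It is non-negative and its integrals over unit intervals are bounded, so it is constant. By Proposition \ref{prop:window}, the constant is $\mathfrak u$.
\end{proof}

\subsection{Reduction to Two-Level Systems}\label{sec:two}

The dimension is again arbitrary. Let $\nu=\e^{-s}$. Define a positive measure on $\{(\lambda,\lambda')\in\R^2:\lambda\neq\lambda'\}$ by
\[
\int\varphi\,\dd\Psi_s\doteq\frac1{\nu^2s^{d+1}}\int\varphi\Big(\frac{E_1-E}\nu,\frac{E_2-E}\nu\Big)\frac{\dd\Phi}{(E_1-E_2)^2}.
\]
Let $k(t)\doteq\e^{-2t}(1-\e^{-2t})^{-1/2}$ for $t>0$, and $k(t)\doteq0$ otherwise. Note that $\int k=1$.

\begin{proposition}[Resonant pairs]\label{prop:two}\mbox{}\newline
For real $f,g\in C_c^\infty(\R)$ with disjoint supports,
\[
\int f\otimes g\,\dd\Psi_s=\frac14\iint f(\lambda)g(\lambda')\int k\big(t+\ln|\lambda-\lambda'|\big)\,U_s(\dd t)\,\dd\lambda\,\dd\lambda'+O(s^{-1/3}).
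\]
\end{proposition}

\begin{proof}
Constants may now depend on $f$ and $g$. Let both be supported in $[-K,K]$. Put $f_\nu\doteq f((\cdot-E)/\nu)$, and similarly for $g$. We use the small parameters $\eta\doteq\exp(-s^{1/6})$ and $\delta\doteq\exp(-s^{1/4})$.

\medskip\noindent\underline{Step 1: The two-level integral.} For $\mathsf h=\left(\begin{smallmatrix}p&\tau\\ \tau&q\end{smallmatrix}\right)$ define
\[
\mathcal K(\tau)\doteq\iint f(\mathsf h)_{12}\,g(\mathsf h)_{12}\,\dd p\,\dd q .
\]
Let $\lambda_\pm$ be the eigenvalues of $\mathsf h$, and $\omega\doteq\lambda_+-\lambda_-=\sqrt{(p-q)^2+4\tau^2}$. Since $fg=0$, the integrand equals $-\tau^2\omega^{-2}\big(f(\lambda_+)g(\lambda_-)+f(\lambda_-)g(\lambda_+)\big)$. It is smooth in $\mathsf h$ and vanishes unless $\|\mathsf h\|\leq K$. So $\mathcal K$ is even, Lipschitz and compactly supported, and $\mathcal K(0)=0$. The map $(p,q)\mapsto(\lambda_+,\lambda_-)$ is two-to-one, with $\dd p\,\dd q=\omega(\omega^2-4\tau^2)^{-1/2}\dd\lambda_+\dd\lambda_-$. Hence
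\begin{equation}\label{Kk}
-\tfrac12\,\mathcal K\big(\tfrac12\e^{-t}\big)=\frac14\iint f(\lambda)g(\lambda')\,k\big(t+\ln|\lambda-\lambda'|\big)\,\dd\lambda\,\dd\lambda' .
\end{equation}
By \eqref{kernel}, it remains to prove that
\begin{equation}\label{goal}
\sum_xx_1^2\,\E\big[f_\nu(H)(0,x)\,g_\nu(H)(0,x)\big]=\nu^2\sum_xx_1^2\,\E\big[w_0w_x\,\mathcal K(\tau_x/\nu)\big]+O(\nu^2s^{d+2/3}).
\end{equation}

\noindent\underline{Step 2: Finite volume.} Use \eqref{HS} and the bound $|G(0,x;z)|\leq|\mathrm{Im}\,z|^{\theta-1}|G(0,x;z)|^\theta$, and the analogous bound for differences of Green functions. With \eqref{loc} and Lemma \ref{lem:apriori} (ii), this gives
\[
\E|f_\nu(H)(0,x)|\leq C\e^{-c|x|},\qquad\E|f_\nu(H)(0,x)-f_\nu(H_{\Lambda_L})(0,x)|\leq C\e^{-cL}.
\]
Also $\E|\mathcal K(\tau_x/\nu)|\leq C\nu^{-\theta}\e^{-c|x|}$. Take $C_3$ large and $\Lambda\doteq\Lambda_{2C_3s}$. Up to $O(\nu^3)$, we may restrict both sums in \eqref{goal} to $|x|\leq C_3s$, and replace the product on the left by
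\[
S_x\doteq f_\nu(H_\Lambda)(0,x)\,g_\nu(H_\Lambda)(0,x).
\]
Let $P$ be the spectral projection of $H_\Lambda$ onto $[E-K\nu,E+K\nu]$, and $N$ its rank. Then $S_x=0$ unless $N\geq2$. Put $\pi_{yz}\doteq P(y,y)P(z,z)-P(y,z)^2\geq0$. By (A3) and a direct computation,
\begin{equation}\label{minami}
\E_{\{y,z\}}\pi_{yz}\leq C\nu^2,\qquad\sum_z\pi_{yz}=(N-1)P(y,y).
\end{equation}
Suppose that an event $\mathcal B$ is contained, for every pair $y,z$, in an event of probability at most $p$ that does not depend on $V_y,V_z$. Since $\sum_{y,z}\pi_{yz}=N(N-1)$, we then have
\begin{equation}\label{pair}
\PP(\mathcal B,\ N\geq2)\leq C\nu^2s^{2d}p .
\end{equation}

\noindent\underline{Step 3: Short distances.} By the Cauchy--Schwarz inequality and \eqref{minami},
\[
\sum_x|S_x|\leq CP(0,0)\,\one[N\geq2]\leq C\sum_z\pi_{0z}.
\]
The sites with $|x|\leq s^{1/3}$ thus contribute $O(\nu^2s^{d+2/3})$ to the left of \eqref{goal}. Their contribution to the right is smaller. From now on $s^{1/3}<|x|\leq C_3s$, and it suffices to show that
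\begin{equation}\label{goalx}
\E S_x=\nu^2\,\E\big[w_0w_x\,\mathcal K(\tau_x/\nu)\big]+\nu^2O(s^{-\infty}).
\end{equation}

\noindent\underline{Step 4: Domination.} Let $r\doteq\lfloor s^{1/3}/20\rfloor$. Consider the disjoint annuli $\mathcal A_j\doteq\{y:\big||y|-3jr\big|\leq r\}$, $j=1,2,3$. Call $\mathcal A_j$ regular if $\|G_{\mathcal A_j}\|\leq1/\eta$ and $|G_{\mathcal A_j}(y,z)|\leq\delta^2$ for $|y-z|\geq r/2$. Let $\mathcal B_1$ be the event that no annulus is regular. Let $\mathcal B_2$ be the event that $H_\Lambda$ has at least three eigenvalues in $[E-\eta,E+\eta]$.

Any two sites $y,z$ miss one of the annuli. On $\mathcal B_2$, the operator $H_{\Lambda\setminus\{y,z\}}$ has an eigenvalue in $[E-\eta,E+\eta]$, by interlacing. So \eqref{loc}, (A2) and \eqref{pair} give
\[
\PP(\mathcal B_1\cup\mathcal B_2,\ N\geq2)=\nu^2O(s^{-\infty}).
\]

Suppose that $N\geq2$ and neither event occurs. Then $N=2$, and the rest of the spectrum is at distance at least $\eta$ from $E$. Let $\mathcal A_j$ be regular and let $\psi\in\mathrm{ran}\,P$ be normalized. The restriction of $\psi$ to $\mathcal A_j$ is $G_{\mathcal A_j}$ applied to the sum of two vectors: the restriction of $(H_\Lambda-E)\psi$, and a bounded vector carried by the boundary of $\mathcal A_j$. Hence $|\psi(y)|\leq s^C\delta^2$ for $|y|\in\{3jr,3jr+1\}$. If $\Pi$ is the projection onto $\ell^2(\Lambda_{3jr})$, this implies $\|(H_\Lambda-E)\Pi\psi\|\leq s^C\delta^2$. Therefore $\|(1-P)\Pi P\|\leq s^C\delta^2/\eta\leq\delta$, and $|P(0,x)|\leq\|[\Pi,P]\|\leq2\delta$.

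Let $\psi_1,\psi_2$ be real orthonormal eigenvectors spanning $\mathrm{ran}\,P$, and $p_i\doteq\psi_i(0)\psi_i(x)$. Then $|S_x|\leq C|p_1p_2|$ and $-\pi_{0x}\leq4p_1p_2\leq P(0,x)^2$. So $|S_x|\leq C(\pi_{0x}+\delta)$. By \eqref{minami} and \eqref{pair}, we conclude that
\begin{equation}\label{UI}
\E\big[|S_x|;\,\mathcal B\big]\leq C\nu^2\,\PP(\mathcal B)+\nu^2O(s^{-\infty})
\end{equation}
for every event $\mathcal B$ that does not depend on $V_0,V_x$.

\medskip\noindent\underline{Step 5: The effective Hamiltonian.} Let $\Lambda'\doteq\Lambda\setminus\{0,x\}$. The block of $(H_\Lambda-z)^{-1}$ at the sites $0,x$ is
\[
\mathbf G(z)=\big(\mathrm{diag}(V_0,V_x)-A(z)\big)^{-1},\qquad A(z)\doteq z+\Gamma(H_{\Lambda'}-z)^{-1}\Gamma^*,
\]
where $\Gamma$ is the hopping from $\Lambda'$ to $\{0,x\}$. Put $A\doteq A(E)$ and $D\doteq A'(E)\geq1$, and let $D_0$ be the diagonal part of $D$. Define
\[
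\mathsf h\doteq\nu^{-1}D_0^{-1/2}\big(\mathrm{diag}(V_0,V_x)-A\big)D_0^{-1/2},\qquad\tilde S_x\doteq\frac{f(\mathsf h)_{12}\,g(\mathsf h)_{12}}{D_{11}D_{22}}.
\]
Taking the diagonal entries $p,q$ of $\mathsf h$ as integration variables gives
\begin{equation}\label{tildeS}
\E_{\{0,x\}}\tilde S_x=\nu^2\iint\rho(A_{11}+\nu D_{11}p)\,\rho(A_{22}+\nu D_{22}q)\,f(\mathsf h)_{12}\,g(\mathsf h)_{12}\,\dd p\,\dd q .
\end{equation}
In the same way, $\E_{\{0,x\}}|\tilde S_x|\leq C\nu^2$.

The event $\mathcal G\doteq\{\|G_{\Lambda'}\|\leq1/\eta,\ |D_{12}|\leq\delta\}$ does not depend on $V_0,V_x$. On it, $A(z)=A+(z-E)D_0+O(\nu\delta)$ for $|z-E|\leq C\nu$. The resolvent identity then gives
\[
\big\|\mathbf G(z)-D_0^{-1/2}(E+\nu\mathsf h-z)^{-1}D_0^{-1/2}\big\|\leq C\nu\delta\,|\mathrm{Im}\,z|^{-2}.
\]
By \eqref{HS}, $|S_x-\tilde S_x|\leq C\delta$ on $\mathcal G$. The difference vanishes unless $N\geq2$ or $\|\mathsf h\|\leq K$. Within $\mathcal G$, these events have probabilities $O(\nu^2s^{2d})$ and $O(\nu^2\eta^{-4})$. Using \eqref{UI} outside $\mathcal G$, we obtain
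\begin{equation}\label{SS}
\E|S_x-\tilde S_x|\leq C\nu^2\,\PP(\mathcal G^c)+\nu^2O(s^{-\infty}).
\end{equation}

\noindent\underline{Step 6: Its parameters.} By (A2), \eqref{loc}, \eqref{geom} and Lemma \ref{lem:apriori} (v), the following bounds hold with probability $1-O(s^{-\infty})$, for $a\in\{0,x\}$:
\begin{gather*}
\|G_\Lambda\|,\ \|G_{\Lambda'}\|\leq1/\eta,\qquad|G(a,a)|\geq\eta,\\
\|G\ee_a-G_\Lambda\ee_a\|\leq\nu^3,\qquad|G_\Lambda(0,x)|+|G_\Lambda^2(0,x)|\leq\delta^2 .
\end{gather*}
We have $\mathrm{diag}(V_0,V_x)-A=\mathbf G(E)^{-1}$ and $D=\mathbf G(E)^{-1}\mathbf G'(E)\mathbf G(E)^{-1}$, where $\mathbf G'(E)$ is the block of $G_\Lambda^2$. Inverting the $2\times2$ matrix gives $|D_{12}|\leq\delta$ and
\[
A_{11}=\hat V_0+O(\delta),\qquad A_{22}=\hat V_x+O(\delta),\qquad|\mathsf h_{12}|=(1+O(\delta))\,\tau_x/\nu+O(\delta).
\]
In particular $\PP(\mathcal G^c)=O(s^{-\infty})$. By Lemma \ref{lem:apriori} (vi), we may also assume that $\hat V_0$ and $\hat V_x$ are at distance at least $\sqrt\delta$ from $v_\pm$. The integral in \eqref{tildeS} then equals $w_0w_x\mathcal K(\tau_x/\nu)+O(\delta)$. On the exceptional event both quantities are bounded. With \eqref{SS}, this proves \eqref{goalx}.
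\end{proof}

\subsection{Scaling Limit of the Conductivity Measure}\label{sec:end}

\begin{proof}[Proof of Theorems \ref{thm:plane} and \ref{thm:all}]
By \eqref{kubo}, for $\nu=\e^{-s}$ and $B\subset(0,\infty)$,
\begin{equation}\label{scaled}
\frac{\Sigma_E(\nu B)}{\nu^3s^{d+1}}=\pi\int\one[\lambda\leq0<\lambda']\,\one_B(\lambda'-\lambda)\,(\lambda'-\lambda)\,\dd\Psi_s .
\end{equation}
By Propositions \ref{prop:window} and \ref{prop:two}, the positive measures $\Psi_s$ are bounded on compact sets away from the diagonal. Take $B=(1/2,1]$ and sum over the frequencies $2^{-j}\nu$. This gives, locally uniformly in $E\in\Xi$,
\begin{equation}\label{upper}
\Sigma_E((0,\nu])\leq C\nu^3\Big(\ln\frac1\nu\Big)^{d+1}\qquad\text{for small }\nu .
\end{equation}

Let $s\to\infty$ along a sequence for which $U_s\to U_\infty$ vaguely. The function of $t$ in \eqref{Kk} is continuous, vanishes for very negative $t$, and decays exponentially. So we may pass to the limit in Proposition \ref{prop:two}. The products $f\otimes g$ determine a Radon measure off the diagonal. Hence $\Psi_s$ converges vaguely to $\frac14q(|\lambda-\lambda'|)\,\dd\lambda\,\dd\lambda'$, where
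\[
q(\omega)\doteq\int k(t+\ln\omega)\,U_\infty(\dd t).
\]
This limit is absolutely continuous. Therefore, for $B=(b_1,b_2]$ with $b_1>0$, the ratio \eqref{scaled} converges to
\[
\frac\pi4\int_{b_1}^{b_2}\omega^2q(\omega)\,\dd\omega .
\]
By \eqref{upper}, the same is true for $b_1=0$.

If $d\leq2$, Theorem \ref{thm:renewal} and $\int k=1$ give $q\equiv\mathfrak u$. As $\pi\mathfrak u/4=\mathfrak m(E)$, this proves Theorem \ref{thm:plane}.

In any dimension, the average in Theorem \ref{thm:all} converges along our sequence to
\[
\frac\pi{4h}\int_0^hq(\e^{-t})\,\dd t=\frac\pi4\int k(t)\,\frac{U_\infty((t,t+h])}h\,\dd t .
\]
By Proposition \ref{prop:window}, this tends to $\mathfrak m(E)$ as $h\to\infty$, uniformly in the limit point. The upper bound is \eqref{upper}. Finally, if $n(E)>0$, choose $h$ such that every window $(t,t+h]$ has $U_\infty$-measure at least $1$. As $k$ decreases on $(0,\infty)$, we get $q\geq k(h)>0$. This is the lower bound.
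\end{proof}

\appendix

\section{Standard Tools}\label{app}

\noindent\textbf{(A1) A priori bound} \cite{AM,AW}. For $\theta\in(0,1)$, any $\Lambda$ and any non-real $z$, one has $\E_{\{a,b\}}|G_\Lambda(a,b;z)|^\theta\leq C_{\theta,\rho}$. By Fatou's lemma this extends to $z=E\in\Xi$.

\medskip\noindent\textbf{(A2) Wegner's estimate} \cite{Weg,AW}. For finite $\Lambda$ and an interval $I$, the probability that $H_\Lambda$ has an eigenvalue in $I$ is at most $\|\rho\|_\infty|I||\Lambda|$.

\medskip\noindent\textbf{(A3) Minami's lemma} \cite{Min,GV}. Let $a\neq b$ and $\mathrm{Im}\,z>0$. If $\mathbf G(z)$ is the block of $(H_\Lambda-z)^{-1}$ at $a,b$, then $\E_{\{a,b\}}\det\mathrm{Im}\,\mathbf G(z)\leq\pi^2\|\rho\|_\infty^2$. For an interval $I$ centered at $E$, one has $\one_I(H_\Lambda)\leq|I|\,\mathrm{Im}(H_\Lambda-E-i|I|/2)^{-1}$. The determinant of the corresponding block of $\one_I(H_\Lambda)$ thus has conditional mean at most $\pi^2\|\rho\|_\infty^2|I|^2$.

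\medskip\noindent\textbf{(A4) Talagrand's inequality} \cite{Tal}, \cite[Section 4.2]{Led}. Let $Z$ be a bounded measurable function of finitely many independent variables $V_i$. Suppose that for each $V$ there are $c_i(V)\geq0$ with $\sum_ic_i(V)^2\leq\varsigma^2$ and
\[
Z(V')\leq Z(V)+\sum_ic_i(V)\,\one[V_i\neq V_i']\qquad\text{for all }V'.
\]
Then $Z$ deviates from its median by $t$ or more with probability at most $4\exp(-t^2/4\varsigma^2)$.

\medskip\noindent\textbf{(A5) Positivity of the density of states} \cite[Theorem 1]{HM}. Under our assumptions on $\rho$, the density of states is essentially bounded away from zero on compact subsets of $(v_--2d,v_++2d)$.

\medskip\noindent\textbf{(A6) Helffer--Sj\"ostrand formula} \cite[Section 2.2]{Dav}. For $f\in C_c^\infty(\R)$ there is a smooth, compactly supported function $\tilde f$ on $\mathbb C$ with $|\bar\partial\tilde f(\zeta)|\leq C|\mathrm{Im}\,\zeta|^2$ such that, for every self-adjoint $A$,
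\begin{equation}\label{HS}
f(A)=\frac1\pi\int\bar\partial\tilde f(\zeta)\,(A-\zeta)^{-1}\,\dd^2\zeta .
\end{equation}
In Section \ref{sec:two} it is applied to $(H-E)/\nu$, $(H_\Lambda-E)/\nu$ and $\mathsf h$, with $z=E+\nu\zeta$.

\begin{thebibliography}{99}
\small

\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Commun. Math. Phys. 157 (1993) 245--278.

\bibitem{ASFH} M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, Commun. Math. Phys. 224 (2001) 219--253.

\bibitem{AW} M. Aizenman and S. Warzel, \emph{Random Operators}, American Mathematical Society, 2015.

\bibitem{Ale} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, Ann. Probab. 25 (1997) 30--55.

\bibitem{ABPR} N. J. B. Aza, J.-B. Bru, W. de Siqueira Pedra and A. Ratsimanetrimanana, Accuracy of classical conductivity theory at atomic scales for free fermions in disordered media, J. Math. Pures Appl. 125 (2019) 209--246.

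\bibitem{Ber} V. L. Berezinskii, Kinetics of a quantum particle in a one-dimensional random potential, Sov. Phys. JETP 38 (1974) 620--627.

\bibitem{BPK} J.-B. Bru, W. de Siqueira Pedra and C. Kurig, Macroscopic conductivity of free fermions in disordered media, Rev. Math. Phys. 26 (2014) 1450008.

\bibitem{BPR} J.-B. Bru, W. de Siqueira Pedra and A. Ratsimanetrimanana, Quantum fluctuations and large deviation principle for microscopic currents of free fermions in disordered media, arXiv:2007.13000.

\bibitem{CGH} J.-M. Combes, F. Germinet and P. D. Hislop, Conductivity and the current-current correlation measure, J. Phys. A 43 (2010) 474010.

\bibitem{CGK} J.-M. Combes, F. Germinet and A. Klein, Generalized eigenvalue-counting estimates for the Anderson model, J. Stat. Phys. 135 (2009) 201--216.

\bibitem{DHL} M. Damron, J. Hanson and W.-K. Lam, The size of the boundary in first-passage percolation, Ann. Appl. Probab. 28 (2018) 3184--3214.

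\bibitem{Dav} E. B. Davies, \emph{Spectral Theory and Differential Operators}, Cambridge University Press, 1995.

\bibitem{GV} G. M. Graf and A. Vaghi, A remark on the estimate of a determinant by Minami, Lett. Math. Phys. 79 (2007) 17--22.

\bibitem{HM} P. D. Hislop and P. M\"uller, A lower bound for the density of states of the lattice Anderson model, Proc. Amer. Math. Soc. 136 (2008) 2887--2893.

\bibitem{ISV} D. Ioffe, S. Shlosman and Y. Velenik, 2D models of statistical physics with continuous symmetry: the case of singular interactions, Commun. Math. Phys. 226 (2002) 433--454.

\bibitem{KLP} W. Kirsch, O. Lenoble and L. Pastur, On the Mott formula for the ac conductivity and binary correlators in the strong localization regime of disordered systems, J. Phys. A 36 (2003) 12157--12180.

\bibitem{KLM} A. Klein, O. Lenoble and P. M\"uller, On Mott's formula for the ac-conductivity in the Anderson model, Ann. of Math. 166 (2007) 549--577.

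\bibitem{KM} A. Klein and P. M\"uller, The conductivity measure for the Anderson model, Zh. Mat. Fiz. Anal. Geom. 4 (2008) 128--150.

\bibitem{Kne} M. Kneser, \"Uber den Rand von Parallelk\"orpern, Math. Nachr. 5 (1951) 241--251.

\bibitem{KS} H. Kunz and B. Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, Commun. Math. Phys. 78 (1980) 201--246.

\bibitem{Led} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.

\bibitem{MW} N. D. Mermin and H. Wagner, Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models, Phys. Rev. Lett. 17 (1966) 1133--1136.

\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, Commun. Math. Phys. 177 (1996) 709--725.

\bibitem{Mott} N. F. Mott, Conduction in non-crystalline systems I and IV, Philos. Mag. 17 (1968) 1259--1268 and 22 (1970) 7--29.

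\bibitem{Pfi} C.-E. Pfister, On the symmetry of the Gibbs states in two dimensional lattice systems, Commun. Math. Phys. 79 (1981) 181--188.

\bibitem{Ric} T. Richthammer, Translation-invariance of two-dimensional Gibbsian point processes, Commun. Math. Phys. 274 (2007) 81--122.

\bibitem{Tal} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, Publ. Math. IH\'ES 81 (1995) 73--205.

\bibitem{Tes} R. Tessera, Speed of convergence in first passage percolation and geodesicity of the average distance, Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018) 569--586.

\bibitem{Weg} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981) 9--15.

\end{thebibliography}

\end{document}
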